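# Tight bounds on the smoothed number of Pareto optima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a binary optimization problem with $n$ variables, one arbitrary objective, and $d\ge 2$ linear objectives whose coefficients are independent with densities at most $\phi$. For quasiconcave densities, the largest possible expected number of Pareto optima was known to lie between about $n^d\phi^d$ and $n^{2d}\phi^d$. We show that it is $\Theta((n^2\phi/\log n)^d)$. When coefficients may also be fixed to zero, we show that it is $\Theta((n^2\phi)^d)$, for arbitrary densities. The upper bounds start from the shifting proof of the Isolation Lemma, in the form developed by Faber and Harris.

## 1. Introduction

An instance consists of a set $S\subseteq\{0,1\}^n$, an arbitrary function $c:S\to\mathbb R$, and a random $d\times n$ matrix $V$. The entries of $V$ are independent, lie in $[-1,1]$, and have densities bounded by $\phi\ge1$. All $d+1$ coordinates of $(Vx,c(x))$ are to be minimized. Let $P$ be the number of Pareto-optimal objective vectors.

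Such an instance is called *$\phi$-smooth*. It is *quasiconcave* if each density is nondecreasing up to some point and nonincreasing after it. Uniform and truncated Gaussian perturbations are examples. In a *zero-preserving* instance, any of the entries may instead be fixed to $0$. The *smoothed number of Pareto optima* of a class is the supremum of $\mathbb EP$ over that class. Asymptotic notation treats $d$ as fixed.

### Previous results

For $d=1$, Beier and Vöcking [1] proved the lower bound $\Omega(n^2)$, and Beier, Röglin and Vöcking [2] proved the upper bound $O(n^2\phi)$. Röglin and Teng [10] gave the first polynomial bound for $d\ge2$. The best previous bounds for $d\ge2$ are the following.

* **Arbitrary densities.** Moitra and O'Donnell [7] proved $O(n^{2d}\phi^{d(d+1)/2})$.
* **Quasiconcave densities.** Brunsch and Röglin [4] proved $O(n^{2d}\phi^d)$.
* **Zero-preserving instances.** The bounds in [4] are $O(n^{d^3+d^2+d}\phi^d)$ for quasiconcave densities and $O((n\phi)^{d^3+d^2+d})$ in general.
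* **Moments.** For fixed $k$ and without zeros, [4] bounds $(\mathbb EP^k)^{1/k}$ by $O(n^{2d}\phi^d)$ for quasiconcave densities and by $O(n^{2d}\phi^{d(d+1)})$ in general.
* **Lower bound.** Brunsch, Goyal, Rademacher and Röglin [3] proved $\Omega(n^{d-1.5}\phi^d)$ for $\phi$ up to an exponential threshold. Their exponent of $n$ becomes $d$ when coefficients of both signs are used.

Thus even the exponent of $n$ was open for every $d\ge2$. See [9] for a survey.

### New results

**Theorem 1.** Every $\phi$-smooth instance, with arbitrary densities and with zeros allowed, satisfies
$$\mathbb EP\le (4e\,n^2\phi)^d,\qquad (\mathbb EP^k)^{1/k}\le 2\,(2^{k+1}dn^2\phi+1)^d\quad(k=1,2,\dots).$$

**Theorem 2.** Let $d\ge2$. Every quasiconcave $\phi$-smooth instance without zeros satisfies
$$\mathbb EP=O\big((n^2\phi/\log n)^d\big).$$
The same holds for arbitrary densities when $\phi$ is bounded.

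**Theorem 3.** Let $d\ge1$, let $n$ be large, and let $1\le\phi\le 2^{n/(4d)}$.

(a) Some $\phi$-smooth instance without zeros has $\mathbb EP=\Omega((n^2\phi/\log n)^d)$.

(b) Some zero-preserving instance has $\mathbb EP=\Omega((n^2\phi)^d)$.

In both cases every random entry is uniform on an interval.

An exponential restriction on $\phi$ is unavoidable, since $P\le2^n$. For $d\ge2$ and $\phi$ in this range we obtain:

| Class | Smoothed number of Pareto optima |
|---|---|
| quasiconcave, no zeros | $\Theta((n^2\phi/\log n)^d)$ |
| zero-preserving, quasiconcave or arbitrary | $\Theta((n^2\phi)^d)$ |
| arbitrary densities, no zeros | between these two |

The exponents of $n$ and $\phi$ are therefore $2d$ and $d$ in all three classes. In the last class, for unbounded $\phi$, we leave a factor $\log^d n$ undetermined.

Theorem 2 and Proposition 7 below also settle the basic average case. For $S=\{0,1\}^n$ and $d+1\ge3$ linear objectives with independent uniform coefficients in $[-1,1]$, we have $\mathbb EP=\Theta((n^2/\log n)^d)$.

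### The idea

Ta-Shma [11] proves the Isolation Lemma of [8] by the shift $w\mapsto w-\chi_e$, which turns a minimum-weight edge $e$ into the unique one. Faber and Harris [6] observe that the shift still works when an arbitrary increasing function is applied to the weights. They sharpen the count by singling out one coordinate and weighting configurations by reciprocal multiplicities.

We take the increasing function to be a quantile function, and shift in favour of each Pareto optimum separately. The shifted solution is Pareto-optimal with a margin of order $1/(n\phi)$. A packing bound then takes the place of injectivity, which gives Theorem 1.

For Theorem 2 we shift one column at a time and count with reciprocal Hamming distances. This gains a factor $\log n$ in the margin against competitors at Hamming distance $\Omega(\log n)$. The main work is to show that, for $d\ge2$, competitors at smaller distance rarely have nearby objective vectors.

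## 2. The shift

Multiply $V$ by $\phi$. **From now on, entries lie in $[-\phi,\phi]$ and densities are at most $1$.** We write $V_j$ for the $j$-th column, $\mathbf 1$ for the all-ones vector, and $\|\cdot\|$ for the maximum norm.

Fix a total order $\prec$ on $S$ along which $c$ is nondecreasing. Call $x$ a *record* if no $y\prec x$ has $Vy\le Vx$ coordinatewise. The first solution attaining a given Pareto-optimal vector is a record. If $c$ is injective, the records are exactly the Pareto optima, and every order comes from an injective $c$. So we may let $P$ count records. For $S'\subseteq S$, let $P(S')$ be the number of records of $S'$ in the inherited order.

We use two elementary facts. First,
$$V(y-x)=\sum_{j:\,y_j\ne x_j}(1-2x_j)V_j. \tag{1}$$
Second, a cube of side $R$ in $\mathbb R^d$ contains at most $(R/\delta+1)^d$ points with pairwise distances greater than $\delta$. All the points $Vx$ lie in a cube of side $n\phi$.

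For $s\in\{\pm1\}^m$, call a Borel set $A\subseteq\mathbb R^m$ *$s$-increasing* if it is closed under moving any coordinate $k$ in direction $s_k$. Let $s^x$ assign the sign $1-2x_j$ to each random entry of column $j$. By (1), the event that $x$ is a record is $s^x$-increasing.

**Lemma 4.** Let $\xi\in[-\phi,\phi]^m$ have independent coordinates with densities at most $1$, and let $\delta>0$. There is a random vector $\xi'\in[-\phi-\delta,\phi+\delta]^m$ such that, for every $s$ and every $s$-increasing $A$:

(a) $\Pr[\xi\in A]\le(1+2\delta)^m\Pr[\xi'-\delta s\in A]$;

(b) $\Pr[\xi\in A,\ \xi-\delta s\notin A]\le m\delta$.

*Proof.* Let $g_k$ be the quantile function of $\xi_k$. The density bound gives $g_k(t')-g_k(t)\ge t'-t$ for $t'\ge t$. Extend $g_k$ to $0$ and $1$ by limits, and then to $[-\delta,1+\delta]$ with slope $1$. Write $g(t)=(g_k(t_k))_k$. Then $\xi$ is distributed as the image under $g$ of a uniform point of $[0,1]^m$. Let $\xi'$ be the image of a uniform point of $[-\delta,1+\delta]^m$.

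If $g(t)\in A$, then $g(t+\delta s)-\delta s\in A$. Hence translation by $\delta s$ maps
$$\{t\in[0,1]^m:g(t)\in A\}\quad\text{into}\quad\{t\in[-\delta,1+\delta]^m:g(t)-\delta s\in A\}.$$
Comparing volumes gives (a).

The translation moves volume at most $m\delta$ out of $[0,1]^m$, so $\Pr[\xi-\delta s\in A]\ge\Pr[\xi\in A]-m\delta$. The first of these events is contained in the second, which gives (b). ∎

## 3. Proof of Theorem 1

**The expectation.** Apply Lemma 4(a) to the random entries of $V$ with $\delta=1/(2n)$. This gives a matrix $V'$ with the same zero entries, whose law does not depend on $x$. Call $x$ *good* if it is a record for the matrix $V'-\delta s^x$. Summing over $x$ gives
$$\mathbb EP\le(1+1/n)^{dn}\,\mathbb E\#\{\text{good }x\}\le e^d\,\mathbb E\#\{\text{good }x\}.$$

Suppose $x$ is good and $y\prec x$. Some coordinate $i$ of $(V'-\delta s^x)(y-x)$ is positive. In particular, row $i$ has a random entry in a column where $x$ and $y$ differ. By (1), $(V'(y-x))_i>\delta$.

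So the points $V'x$ for good $x$ have pairwise distances greater than $\delta$. They lie in a cube of side $n(\phi+\delta)$. Hence there are at most $(2n^2\phi+n+1)^d\le(4n^2\phi)^d$ of them.

**The moments.** Replace $S$ by a subset $S'$ maximizing $\mathbb EP(S')^k$, and call the maximum $F$. Put
$$P_j=P(\{x\in S:x_j=0\})+P(\{x\in S:x_j=1\}).$$
Then $P\le P_j$, the variable $P_j$ does not depend on column $j$, and $\mathbb EP_j^k\le2^kF$.

Let $\delta=1/(2^{k+1}dn)$. Call $x$ *$i$-robust* if no $y\prec x$ has $V(y-x)\le\delta(e_1+\dots+e_i)$. This event is $s^x$-increasing. The $0$-robust solutions are the records. By packing, at most $G=(n\phi/\delta+1)^d$ solutions are $d$-robust.

Suppose $x$ is $(i-1)$-robust and $y$ witnesses that it is not $i$-robust. Then $0<(V(y-x))_i\le\delta$, so there is a random entry $V_{ij}$ with $y_j\ne x_j$. Subtracting $\delta(1-2x_j)$ from that entry destroys the $(i-1)$-robustness of $x$.

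Let $b_{ij}$ count the solutions $x$ that are $(i-1)$-robust before this change and not after it. Then $P\le G+\sum_{i,j}b_{ij}$. Given the other columns, only the solutions counted by $P_j$ can contribute to $b_{ij}$. By Lemma 4(b), each does so with probability at most $\delta$. Therefore
$$F\le G\,\mathbb EP^{k-1}+\sum_{i,j}\mathbb E[P_j^{k-1}b_{ij}]\le GF^{1-1/k}+dn\delta\,2^kF=GF^{1-1/k}+F/2 .$$
Thus $F^{1/k}\le2G$. ∎

## 4. Proof of Theorem 2

### 4.1 Set-up

We use only that $d\ge2$, that all entries are random, and that each rescaled density $f\le1$ satisfies
$$\sum_{m\in\mathbb Z}\ \sup_{[m,m+1]}f\le\kappa$$
for a constant $\kappa$. For arbitrary densities we can take $\kappa=2\phi+3$.

For quasiconcave densities we can take $\kappa=4$. Indeed, at most three of the intervals are at distance less than $1$ from the mode. On each other interval, the supremum is at most the integral of $f$ over the adjacent interval toward the mode.

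In this section $C$ denotes constants depending only on $d$ and $\kappa$. By Theorem 1 we may assume that $n$ is large.

**Averaging over records.** Replace $S$ by a subset $S'$ maximizing $\mathbb EP(S')$, and call the maximum $F$. For $J\subseteq[n]$, let $R_x^J$ be the event that $x$ is a record of $\{y\in S:y_J=x_J\}$. This event does not depend on the columns in $J$, and it grows with $J$. For a family $Z=(Z_x)_{x\in S}$ of nonnegative random variables, define
$$\langle Z\rangle_J=\frac1F\sum_{x\in S}\mathbb E\big[1_{R_x^J}\,Z_x\big].$$
Write $\mathbb E_k$ and $\Pr_k$ for integration over column $k$ alone. The maximality of $F$ and the two properties of $R_x^J$ give
$$\langle1\rangle_J\le2^{|J|},\qquad \langle Z\rangle_J\le\langle\mathbb E_kZ\rangle_{J\cup\{k\}}. \tag{2}$$
We will only need $|J|\le3$.

The objects below may depend on $x$, and we suppress this in the notation. Put
$$v_k=(1-2x_k)V_k,\qquad v(u)=\sum_{k\in u}v_k\quad(u\subseteq[n]).$$

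**Coordinates.** Let $H=\{p\in\mathbb R^d:p_d=0\}$, with its $(d-1)$-dimensional measure $|\cdot|$. Let $\pi(q)=q-q_d\mathbf 1\in H$. The map $q\mapsto(\pi(q),q_d)$ preserves volume, and $\|\pi(q)\|\le2\|q\|$.

The letter $W$ ranges over the unit cubes of the integer lattice in $\mathbb R^d$. Each $\pi(W)$ lies in a cube of side $2$ in $H$. Let $\omega_{k,W}$ be the supremum of the density of $V_k$ on $W\cup(-W)$. Then $\sum_W\omega_{k,W}\le2\kappa^d$, and for $Z\ge0$,
$$\mathbb E_k[1_{v_k\in W}Z]\le\omega_{k,W}\int_{\pi(W)}\int_{\mathbb R}Z\big|_{v_k=a+t\mathbf 1}\,dt\,da. \tag{3}$$

### 4.2 Sparse families have few collisions

Fix an integer $r\ge1$ such that $B:=(\ln n)/r\ge400$, and put $\tau=B^3r/n$.

For a nonrandom family $\mathcal U$ of subsets of $[n]$ and a point $p\in\mathbb R^d$, put
$$h_u(p)=\max_i\,(v(u)-p)_i,\qquad h(p)=\min_{u\in\mathcal U}h_u(p).$$
These functions are $1$-Lipschitz, and they decrease by $t$ when $t\mathbf 1$ is added to $p$.

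Call $u\in\mathcal U$ *near-optimal at $p$* if $h_u(p)\le h(p)+\tau$. This property depends on $p$ only through $\pi(p)$. Let $N_{\mathcal U}(p)$ be the union of the near-optimal sets. Let $A_{\mathcal U}(p)$ be the set of indices lying in some, but not all, near-optimal sets. Both are empty if $\mathcal U$ is empty. Otherwise define
$$\Delta_k(p)=\min_{u\ni k}h_u(p)-\min_{u\not\ni k}h_u(p),$$
where $\min\emptyset=\infty$. Then
$$k\in N_{\mathcal U}(p)\iff\Delta_k(p)\le\tau,\qquad k\in A_{\mathcal U}(p)\iff|\Delta_k(p)|\le\tau .$$
Adding $t\mathbf 1$ to $v_k$ adds $t$ to $\Delta_k(p)$ for every $p$. This is the threshold argument of [8], and with (3) it gives
$$\Pr\nolimits_k[v_k\in W,\ k\in A_{\mathcal U}(p)]\le C\tau\,\omega_{k,W}. \tag{4}$$

Call $p\in H$ a *collision* if two distinct sets $u,u'$ are near-optimal at $p$ and satisfy $\|v(u)-v(u')\|\le\tau$. Let $K$ be the set of collisions.

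**Lemma 5.** Fix $j$. For each $x$, fix a family $\mathcal U$ of subsets of $[n]\setminus\{j\}$ of size at most $r$, and a cube $\Omega\subset H$ of side $2$. Then
$$\big\langle\,|K\cap\Omega|\,\big\rangle_{\{j\}}\le CB^{-2}.$$

*Proof.* We show that, at most points $p$, the difference of two near-optimal sets belongs to a short list that can be written down without seeing one of its columns. That column then makes a collision unlikely. Write $N=N_{\mathcal U}$ and $A=A_{\mathcal U}$.

**Step 1: indices in $A(p)$ are usually used at many other points.** Put $\alpha=B^{-5}$ and
$$\rho_l=|\{p\in\Omega:l\in N(p)\}|,\qquad X(p)=\sum_{l\in A(p)}\ln^+(\alpha/\rho_l),$$
where $\ln^+=\max(\ln,0)$.

Fix $l$ and all other columns, and write $v_l=a+t\mathbf 1$ with $a\in H$ fixed. The function
$$\Phi(p)=|\{p'\in\Omega:\Delta_l(p')\le\Delta_l(p)\}|$$
does not depend on $t$. As for any distribution function, $|\{p\in\Omega:\Phi(p)\le z\}|\le z$ for all $z\ge0$. Hence
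$$\int_\Omega\ln^+(\alpha/\Phi(p))\,dp\le\int_0^\infty\alpha e^{-y}\,dy=\alpha .$$

For a given $p$, the values of $t$ with $l\in A(p)$ have measure at most $2\tau$. For these values $\Delta_l(p)\le\tau$, so $\rho_l\ge\Phi(p)$. By (3),
$$\mathbb E_l\int_\Omega1_{l\in A(p)}\ln^+(\alpha/\rho_l)\,dp\le C\tau\alpha .$$
Summing over $l$ and using (2),
$$\Big\langle\int_\Omega X\Big\rangle_{\{j\}}\le Cn\tau\alpha=CrB^{-2}. \tag{5}$$

**Step 2: bounding $\rho_l$ without column $k$.** For $k\ne j$, let
$$\mathcal U_0=\{u\in\mathcal U:k\notin u\},\qquad\mathcal U_1=\{u\setminus\{k\}:k\in u\in\mathcal U\}.$$
For $l\ne k$ and a unit cube $W$, define
$$\rho_l^{k,W}=|\{p\in\Omega:l\in N_{\mathcal U_0}(p)\}|+|\{p\in\Omega-\pi(W):l\in N_{\mathcal U_1}(p)\}|,$$
where $\Omega-\pi(W)$ is the set of differences. Put $\Sigma^{k,W}=\sum_{l\ne k}\rho_l^{k,W}$. None of these numbers depends on column $k$.

Suppose $u$ is near-optimal at $p$ in $\mathcal U$. If $k\notin u$, then $u$ is near-optimal at $p$ in $\mathcal U_0$. If $k\in u$, then $u\setminus\{k\}$ is near-optimal at $p-\pi(v_k)$ in $\mathcal U_1$. Therefore
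$$\rho_l\le\rho_l^{k,W}\quad\text{whenever }v_k\in W. \tag{6}$$

For $b=0,1$, the set $N_{\mathcal U_b}(p)$ has at most $r$ elements outside $A_{\mathcal U_b}(p)$. The domains $\Omega$ and $\Omega-\pi(W)$ have bounded measure. Applying (4) to $\mathcal U_b$ and each index $l$, and then using (2), we get
$$\langle\Sigma^{k,W}\rangle_{\{j,k\}}\le C(r+n\tau)\le Cn\tau .$$

Let $W(k)$ be the cube containing $v_k$, which is almost surely unique. Put $Y(p)=\sum_{k\in A(p)}\Sigma^{k,W(k)}$. By (2) and (4),
$$\Big\langle\int_\Omega Y\Big\rangle_{\{j\}}\le C\tau\sum_{k\neq j}\sum_W\omega_{k,W}\langle\Sigma^{k,W}\rangle_{\{j,k\}}\le C(n\tau)^2=CB^6r^2. \tag{7}$$

Call $p\in\Omega$ *typical* if $X(p)\le r$ and $Y(p)\le B^8r^2$. By (5), (7) and Markov's inequality, the atypical points contribute at most $CB^{-2}$ to $\langle|K\cap\Omega|\rangle_{\{j\}}$.

**Step 3: the lists.** Let $\mathcal L^{k,W}$ consist of the vectors $w\in\{0,\pm1\}^n$ with $w_k\ne0$ whose support $I$, of size $s$, satisfies
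$$s\le2r,\qquad\Sigma^{k,W}\le\frac{B^8r^2}{s},\qquad\prod_{l\in I\setminus\{k\}}\rho_l^{k,W}\ge\alpha^{2r}e^{-r}.$$
This list does not depend on column $k$.

The sum of the products $\prod_l\rho_l^{k,W}$ over all sets of $s-1$ indices is at most $(\Sigma^{k,W})^{s-1}/(s-1)!$. Using $s^{s-1}\ge(s-1)!$, we obtain
$$\#\mathcal L^{k,W}\le e^rB^{10r}\sum_{s=1}^{2r}2^s\frac{(B^8r^2/s)^{s-1}}{(s-1)!}\le(4eB^{26})^r\sum_{i\ge0}\frac{r^{2i}}{(i!)^2}\le(4e^3B^{26})^r\le\sqrt n .$$
The last step uses $r=(\ln n)/B$ and the inequality $\ln(4e^3B^{26})\le B/2$, valid for $B\ge400$.

Now let $p$ be a typical collision, witnessed by $u$ and $u'$. Put $w=\chi_u-\chi_{u'}$. Its support $I$ lies in $A(p)$ and has size $1\le s\le2r$. Since $Y(p)\le B^8r^2$, some $k\in I$ has $\Sigma^{k,W(k)}\le B^8r^2/s$. By (6),
$$\prod_{l\in I\setminus\{k\}}\rho_l^{k,W(k)}\ge\prod_{l\in I\setminus\{k\}}\rho_l\ge\alpha^{s-1}e^{-X(p)}\ge\alpha^{2r}e^{-r}.$$

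So if a typical collision exists, then for some $k$ and $W$ the following event occurs:

> $v_k\in W$, and some $w\in\mathcal L^{k,W}$ has $\|\sum_lw_lv_l\|\le\tau$.

Since $w_k=\pm1$, this event has $\Pr_k$-probability at most $\sqrt n\,\omega_{k,W}(2\tau)^d$. Sum over $k$ and $W$ and apply (2). The typical collisions contribute at most $Cn^{3/2}\tau^d$.

Finally, $B\le\ln n$, $\tau\le(\ln n)^3/n$ and $d\ge2$. Hence $n^{3/2}\tau^d\le C(\ln n)^{-2}\le CB^{-2}$. ∎

### 4.3 Most records have no close predecessor

Put $\sigma=\varepsilon(\ln n)/n$, where $\varepsilon\in(0,1]$ will be chosen at the end. No constant $C$ depends on $\varepsilon$.

Call $y$ a *close predecessor* of $x$ if $y\prec x$ and $\|V(y-x)\|\le\sigma$. Let $D_{j,r}$ be the indicator that $x$ is a record and has a close predecessor $y$ with $y_j\ne x_j$ at Hamming distance at most $r$.

**Lemma 6.** For every $j$:

(a) $\langle D_{j,n}\rangle_\emptyset\le2d\sigma$;

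(b) if $B=(\ln n)/r\ge400$, then $\langle D_{j,r}\rangle_\emptyset\le C\sigma B^{-2}$.

*Proof.* (a) If $D_{j,n}=1$, then $x$ is a record and stops being one when $\sigma\mathbf 1$ is subtracted from $v_j$. Lemma 4(b) gives $\mathbb E_jD_{j,n}\le d\sigma$. Now apply (2).

(b) Use the notation of Section 4.2, noting that $\sigma/\tau=\varepsilon B^{-2}\le1/6$. Let $\mathcal U$ consist of the sets $\{k\ne j:y_k\ne x_k\}$, where $y\prec x$, $y_j\ne x_j$, and $y$ is at Hamming distance at most $r$ from $x$. If $y$ gives the set $u$, then $V(y-x)=v(u)+v_j$. Hence $D_{j,r}=1$ implies $-v_j\in Q$, where
$$Q=\{q\in\mathbb R^d:h(q)>0\text{ and }\|v(u)-q\|\le\sigma\text{ for some }u\in\mathcal U\}.$$

The set $Q$ does not depend on column $j$. On $Q$ we have $0<h\le\sigma$. So if $\Omega_W\supseteq\pi(W)$ is a cube of side $2$, then
$$\mathbb E_jD_{j,r}\le\sum_W\omega_{j,W}\operatorname{vol}(Q\cap W)\le\sigma\sum_W\omega_{j,W}\,|\pi(Q)\cap\Omega_W| . \tag{8}$$

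Take $q,q'\in Q$, with witnesses $u,u'$ and projections $p,p'$, and suppose $\|p-p'\|\le\tau/4$. Since $q_d=h(p)-h(q)$, and likewise for $q'$, we have $|q_d-q'_d|\le\tau/4+\sigma$. Thus $\|q-q'\|\le\tau/2+\sigma$.

It follows that $v(u)$ and $v(u')$ are within $\tau$ of each other and of $q$. Since $h(q)>0$, both sets are near-optimal at $q$, and hence at $p$. If $p\notin K$, this forces $u=u'$. In that case $\|q-q'\|\le2\sigma$, so $\|p-p'\|\le4\sigma$.

We have shown that $\pi(Q)\setminus K$ meets each cube of side $\tau/4$ in a set of diameter at most $4\sigma$. Covering $\Omega_W$ by $C\tau^{-(d-1)}$ such cubes gives
$$|\pi(Q)\cap\Omega_W|\le C(\sigma/\tau)^{d-1}+|K\cap\Omega_W|\le CB^{-2}+|K\cap\Omega_W| .$$
Insert this in (8), and apply (2) and Lemma 5. ∎

To finish, let $D$ be the indicator that $x$ is a record with a close predecessor. Let $r_0$ be the largest power of two not exceeding $(\ln n)/400$. A close predecessor at Hamming distance $s$ is counted by $s$ different indices $j$. Hence
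$$D\le\frac1{r_0}\sum_jD_{j,n}+\sum_{r\in\{1,2,4,\dots,r_0\}}\frac2r\sum_jD_{j,r}.$$
By Lemma 6,
$$\langle D\rangle_\emptyset\le1600\,d\varepsilon+C\varepsilon\sum_{r\in\{1,2,4,\dots,r_0\}}\frac r{\ln n}\le C\varepsilon .$$
Choose $\varepsilon$ so that this is at most $1/2$.

The points $Vx$, for records $x$ without a close predecessor, have pairwise distances greater than $\sigma$. Therefore
$$F\le(n\phi/\sigma+1)^d+F/2,$$
and so $F=O((n^2\phi/\log n)^d)$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

We first treat $\phi=1$, and then gain the factor $\phi^d$. Notation in this section is independent of Section 4, and constants depend only on $d$.

### 5.1 Random linear objectives

We optimize a weighted sum of the objectives and then flip $O(\log n)$ variables of small reduced cost. This device comes from the study of random knapsack problems, for example by Dyer and Frieze [5].

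**Proposition 7.** Let $S=\{0,1\}^n$, and let all $d+1$ objectives be linear with independent uniform coefficients in $[-1,1]$. Then $\mathbb EP=\Omega((n^2/\log n)^d)$.

*Proof.* Rescale the last objective $c\cdot x$ so that each $c_j$ is uniform on $[-L,L]$, where $L=2d+1$. Put
$$r=\lceil d\log_2n\rceil,\qquad\sigma=\frac{6Lr}n,\qquad\rho=2\sqrt{dr},\qquad N=\big\lfloor\eta\,(n/\sqrt r)^d\big\rfloor,$$
where $\eta\in(0,1)$ is a small constant. Then $N\le2^r$, and $r\sigma\le1$ for large $n$.

For $\lambda\in[1,2]^d$, put $b_j=b_j(\lambda)=c_j+\lambda\cdot V_j$. Let $x^\lambda$ be the minimizer of $b\cdot x$, so that $x^\lambda_j=1$ exactly when $b_j<0$.

Whatever the value of $V_j$, the conditional density of $b_j$ is at most $1/(2L)$, with equality on $[-1,1]$. Consequently, **given $b$, the columns with $|b_j|\le1$ are independent and uniform on $[-1,1]^d$.**

**Step 1: many Pareto optima near $x^\lambda$.** Fix $\lambda$. For $u\subseteq[n]$, let $x(u)$ be $x^\lambda$ with the coordinates in $u$ flipped. Its *loss* is
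$$\ell(u)=b\cdot x(u)-b\cdot x^\lambda=\sum_{j\in u}|b_j|.$$
Almost surely all losses are distinct. With probability $1-o(1)$, both of the following hold:

1. At least $3r$ indices have $|b_j|\le\sigma$.
2. At most $\sqrt n$ sets $u$ have $|u|\le\theta r$ and $\ell(u)\le2r\sigma$. Here $\theta=\theta(d)\in(0,1)$ is a small constant.

The first count is binomial with mean $6r$. The second count has expectation at most
$$\sum_{k\le\theta r}\binom nk\frac{(2r\sigma/L)^k}{k!}\le\sum_{k\le\theta r}\frac{(12r^2)^k}{(k!)^2}\le\theta^{-2\theta r}\sum_{k\ge0}\frac{(12\theta^2r^2)^k}{(k!)^2}\le\theta^{-2\theta r}e^{7\theta r}.$$
This is at most $n^{1/4}$ for small $\theta$, so Markov's inequality applies. Condition on a vector $b$ with both properties.

Let $T$ be the family of the $N$ sets of smallest loss, and let $t$ be the largest loss in $T$. The family $T$ is closed under taking subsets, so its members have size at most $\log_2N\le r$. By property 1, at least $2^r$ sets have loss at most $r\sigma$. Hence $t\le r\sigma\le1$.

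Let $M(z)$ be the number of sets of loss at most $z$. For $z\le t$, each set of loss at most $z-\sigma$ can be extended in at least $2r$ ways by an index with $|b_j|\le\sigma$. Each resulting set has loss at most $z$ and arises at most $r$ times. Thus $M(z-\sigma)\le M(z)/2$, and
$$\sum_{u'\in T}(t-\ell(u'))^d\le\sum_{k\ge0}2^{-k}N\big((k+1)\sigma\big)^d\le CN\sigma^d. \tag{9}$$

Fix $u\in T$ and suppose $x(u')$ dominates $x(u)$. In the identity
$$\ell(u)-\ell(u')=c\cdot(x(u)-x(u'))+\sum_i\lambda_i\big(V(x(u)-x(u'))\big)_i,$$
every term on the right is nonnegative. Hence $u'\in T$ and
$$V(x(u)-x(u'))\in[0,\,t-\ell(u')]^d. \tag{10}$$

For a fixed $u'\in T\setminus\{u\}$, the coordinates of this vector are independent. Each is a sum of $k=|u\triangle u'|$ independent uniform variables on $[-1,1]$. Such a sum has density at most $C/\sqrt k$, by the local limit theorem. So (10) has probability at most $C(t-\ell(u'))^dk^{-d/2}$.

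Since $\ell(u\triangle u')\le2r\sigma$, property 2 shows that at most $\sqrt n$ choices of $u'$ have $k\le\theta r$. By (9), the probability that $x(u)$ is dominated is at most
$$C\sqrt n\,(r\sigma)^d+CN\sigma^d(\theta r)^{-d/2}\le o(1)+C'\eta .$$
Choose $\eta$ so that this is at most $1/6$ for large $n$.

Also $\mathbb E\|Vx(u)-Vx^\lambda\|_2^2\le dr/3$, so this distance exceeds $\rho$ with probability at most $1/12$.

Let $Z_\lambda\le N$ count the sets $u\in T$ for which $x(u)$ is Pareto-optimal and $\|Vx(u)-Vx^\lambda\|_2\le\rho$. Removing the conditioning on $b$,
$$\mathbb EZ_\lambda\ge(3/4-o(1))N\ge N/2. \tag{11}$$

**Step 2: different weights give different solutions.** Take $\lambda\ne\lambda'$ in $[1,2]^d$. Write $\lambda'-\lambda=sa$, where $\|a\|_2=1$ and $0<s\le\sqrt d$. Since $b_j(\lambda')=b_j(\lambda)+s\,a\cdot V_j$, every term of
$$a\cdot(Vx^\lambda-Vx^{\lambda'})=\sum_j(a\cdot V_j)(x_j^\lambda-x_j^{\lambda'})$$
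is nonnegative. The $j$-th term is at least $1/2$ whenever
$$a\cdot V_j\ge\tfrac12\quad\text{and}\quad-\frac s{2\sqrt d}<b_j(\lambda)<0 .$$
The first condition holds if every coordinate of $V_j$ has magnitude at least $1/2$ and the sign of the corresponding coordinate of $a$. So these events, which are independent over $j$, each have probability at least $\gamma s$, where $\gamma=4^{-d}/(4L\sqrt d)$. If $Y$ is the number that occur, then
$$\Pr\big[\|Vx^\lambda-Vx^{\lambda'}\|_2\le2\rho\big]\le\Pr[Y\le4\rho]\le2^{4\rho}\,\mathbb E2^{-Y}\le e^{3\rho-\gamma sn/2}.$$

Let $\Lambda\subset[1,2]^d$ be a grid of spacing $A\rho/n$, where $A$ is a large constant. Call $\lambda\in\Lambda$ *separated* if $\|Vx^\lambda-Vx^{\lambda'}\|_2>2\rho$ for every other $\lambda'\in\Lambda$. For large $A$, a given $\lambda$ fails to be separated with probability at most
$$\sum_{z\in\mathbb Z^d\setminus\{0\}}e^{\rho(3-\gamma A\|z\|_2/2)}\le\frac14 .$$

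By (11) and $Z_\lambda\le N$, we have $\mathbb E[Z_\lambda1_{\lambda\text{ separated}}]\ge N/4$. Distinct separated grid points count disjoint sets of solutions. Therefore
$$\mathbb EP\ge\frac N4\,\#\Lambda=\Omega\big((n/\sqrt r)^{2d}\big)=\Omega\big((n^2/\log n)^d\big).\qquad∎$$

By averaging, the same bound holds for some fixed $c$ that is injective on $S$. This proves Theorem 3(a) for $\phi=1$.

### 5.2 Zero-preserving instances

We recall the one-row example of Beier and Vöcking [1], with a short proof. Order $\{0,1\}^m$ by decreasing $\sum_j2^jx_j$, and let the coefficients $\xi_1,\dots,\xi_m$ be uniform on $[0,1]$. The set $R_j$ of record values for the first $j$ variables satisfies
$$R_0=\{0\},\qquad R_{j+1}=(R_j+\xi_{j+1})\cup\big(R_j\cap[0,\xi_{j+1})\big).$$

By induction, $0\in R_j$, and the expected counting measure of $R_j$ has constant density $j$ on $(0,1)$. Indeed, at $t\in(0,1)$ the two parts of $R_{j+1}$ contribute densities $1+jt$ and $j(1-t)$. Hence $\mathbb E\#R_{j+1}=\mathbb E\#R_j+1+j/2$, and $\mathbb E\#R_m\ge m^2/4$.

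Now take $d$ independent copies with $m=\lfloor n/d\rfloor$, on disjoint blocks of variables. Let row $i$ be zero outside block $i$, and order solutions lexicographically by blocks.

Every tuple $x$ of records is a record. For if $y\prec x$ and $i$ is the first block in which they differ, then $(Vy)_i>(Vx)_i$. Thus $\mathbb EP\ge(m^2/4)^d$. This proves Theorem 3(b) for $\phi=1$.

### 5.3 The factor $\phi^d$

We use a version of the cloning construction of Brunsch and Röglin (see [3]). If $\phi<24d$, the instances above suffice. Otherwise, start with either instance on $\lfloor n/2\rfloor$ variables. Its entries lie in $[-1,1]$. Put $D=\lfloor\log_2(\phi/(24d))\rfloor$.

For each $i\in[d]$ and $0\le b<D$, add a bundle of $n_b=\lceil6n2^b/\phi\rceil$ variables, which must all be equal in a feasible solution. Each column of this bundle is uniform on
$$\frac{3n2^b}{n_b}\,e_i+[-1,1]^d .$$
These entries have density $1/2$ and magnitude at most $\phi/2+1\le\phi$. The number of new variables is at most $d(D+6n2^D/\phi)\le n/2$. Any unused variables are required to be $0$.

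A solution is now a pair $(x,g)$, where $x$ is a solution of the starting instance and $g\in\{0,\dots,2^D-1\}^d$ encodes the bundles in binary. Its image under $V$ is within distance $n$ of $3ng$. Order the solutions by decreasing $\sum_ig_i$, then by a fixed order on $g$, and then by the original order on $x$.

If $(x',g')\prec(x,g)$ and $g'\ne g$, then $g_i'>g_i$ for some $i$. In objective $i$, the earlier solution is then worse by at least $3n-2n>0$. So $(x,g)$ is a record whenever $x$ is.

The number of records has been multiplied by $2^{Dd}\ge(\phi/(48d))^d$. This proves Theorem 3. ∎
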